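\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath,bm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\I}{\mathrm i}
\newcommand{\E}{\mathrm e}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\be}{{\bm e}}
\newcommand{\by}{\mathbf y}
\newcommand{\bp}{\mathbf p}
\allowdisplaybreaks

\title[Infinitely many solutions]{Infinitely many solutions for the nonlinear Schr\"odinger equation with a localized magnetic field and constant electric potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the subcritical nonlinear Schr\"odinger equation with constant electric potential has infinitely many standing waves for every magnetic field that has compact support or decays at a fast exponential rate. The result holds in all dimensions $N\ge2$ and needs no symmetry, no smallness and no semiclassical limit. The proof also gives infinitely many real solutions of $-\Delta u+u=|u|^{p-1}u$ in an arbitrary exterior domain.
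\end{abstract}
\maketitle

\section{Introduction}

We consider the Schr\"odinger equation with an external electromagnetic field in $\R^N$, $N\ge 2$,
\[
\I\e\,\partial_t\psi=(\I\e\nabla+\bm A(x))^2\psi+Q(x)\psi-|\psi|^{p-1}\psi .
\]
Here $\e>0$, and $1<p<\frac{N+2}{N-2}$ ($p>1$ if $N=2$). The magnetic potential $\bm A:\R^N\to\R^N$ is smooth, and its field is the matrix $\bm B=(B_{jk})$, $B_{jk}=\partial_jA_k-\partial_kA_j$. A standing wave $\psi=\E^{\I\lambda t/\e}u(x)$ corresponds to a complex-valued solution of
\begin{equation}\label{NLS}
(\I\e\nabla+\bm A)^2u+V(x)u=|u|^{p-1}u,\qquad V=Q+\lambda .
\end{equation}

The study of \eqref{NLS} goes back to Esteban and Lions \cite{EL}; see also \cite{AS,BNV}. Most later results concern the limit $\e\to0$, in which solutions concentrate at critical points of $V$ \cite{FW,CS,CJT}, or at minima of an energy depending on $V$ and $\bm B$ if the field is strong \cite{DV}. Wang and Zhao \cite{WZ} asked what the magnetic field does on its own, that is, when $V$ is constant. They showed that for small $\e$ it places peaks at critical points of the norm of $\bm B$.

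For fixed $\e$ the problem is harder. If $V\equiv1$ and $\bm B\not\equiv0$ vanishes at infinity, there is no ground state, because the field raises the energy and minimizing sequences escape. Li, Peng and Wang \cite{LPW} found infinitely many solutions for radially symmetric, slowly decaying potentials. Multiplicity is a classical question even when $\bm A=0$. Infinitely many solutions were obtained by Cerami, Devillanova and Solimini \cite{CDS}, by Wei and Yan \cite{WY}, by Cerami, Passaseo and Solimini \cite{CPS}, and in \cite{AW,DWY,MP}. In these works $V$ tends to its limit \emph{slowly}, so that its tail can balance the interaction of distant peaks. Without such a tail, and without symmetry, the results we know give finitely many solutions \cite{BLi,CW}. The model case is an exterior domain. There Benci and Cerami \cite{BC} and Bahri and Lions \cite{BL} found one positive solution, and more solutions are known under symmetry \cite{CC}; see the survey \cite{Ce}. As far as we know, the existence of infinitely many solutions has remained open both for a general exterior domain and for a general compactly supported magnetic field.

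Our aim is to settle both questions. A solution always means a weak solution in the completion of $C_c^\infty$ for the norm $(\int|(\I\e\nabla+\bm A)u|^2+|u|^2)^{1/2}$.

\begin{theorem}\label{t1}
Let $\e>0$ and assume that $|\bm B(x)|+|\nabla\bm B(x)|\le C\E^{-\mu|x|}$ for some $\mu>2/\e$. Then
\begin{equation}\label{main}
(\I\e\nabla+\bm A)^2u+u=|u|^{p-1}u\qquad\text{in }\R^N
\end{equation}
has a sequence of solutions with $\int|u|^{p+1}\to\infty$. In particular, if $\bm B$ has compact support, \eqref{main} has infinitely many solutions, distinct modulo constant phases, for every $\e>0$.
\end{theorem}

We may also add a repulsive electric potential and an obstacle. Let $w$ be the positive radial $H^1$ solution of $-\Delta w+w=w^p$ in $\R^N$.

\begin{theorem}\label{t2}
Let $\Omega=\R^N\setminus K$, where $K$ is either empty or a compact set with nonempty interior. Let $V$ be measurable, $V\ge1$, and assume that
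\[
|\bm B(x)|+|\nabla \bm B(x)|+V(x)-1\le C\E^{-\mu|x|}\qquad\text{for some }\mu>2 .
\]
Exclude the trivial case in which $K=\emptyset$, $\bm B\equiv0$ and $V=1$ a.e. Then for every large integer $n$ the problem
\begin{equation}\label{gen}
(\I\nabla+\bm A)^2u+Vu=|u|^{p-1}u\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\end{equation}
has a solution $u_n$ with the following form. There are points $\zeta_1,\dots,\zeta_m$, with $n\le m\le Cn$, such that as $n\to\infty$
\[
\Big\||u_n|-\sum_{j=1}^m w(\cdot-\zeta_j)\Big\|_{L^\infty}\to0,\qquad \min_j|\zeta_j|\to\infty,\qquad \min_{j\ne k}|\zeta_j-\zeta_k|\to\infty .
\]
If $\bm A=0$, then $u_n$ can be taken real-valued.
\end{theorem}

\begin{remark}
The field may have any size and shape, and in the plane any total flux. With $\bm A=0$ and $V\equiv1$, Theorem \ref{t2} gives infinitely many real solutions in every exterior domain.
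\end{remark}

\begin{remark}
The condition $V\ge1$ is used in an essential way, and potentials for which $V-1$ changes sign are not covered. No sign condition is needed on $\bm B$, because of the diamagnetic inequality. We do not claim that the rate $\mu>2$ is optimal.
\end{remark}

Since no tail is available to hold the peaks, they must hold each other. We place them along two concentric octagons joined by eight spokes, with attraction along the inner octagon and the spokes, and repulsion along the outer octagon. Networks of this type were discovered by Musso, Pacard and Wei \cite{MPW} for the autonomous equation; see also \cite{AMPW}, and \cite{AMW} for their nondegeneracy among real functions. Our network has a large inner cell and may carry currents. It is rigid, and we put it around the region where the field lives.

The difficulty is to fix its position. The force of the field on the network is far smaller than the error of the Lyapunov--Schmidt reduction. We compute it from an exact momentum identity, in which all internal forces cancel; local Pohozaev identities are used in a similar spirit in \cite{PWY}. The main new step is that the diamagnetic inequality determines the \emph{sign} of this force: any field repels the network from a distance. Wa\.zewski's principle \cite{Co} then produces a solution.

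In Section \ref{s2} we construct the network and the approximate solution. Section \ref{s3} solves the projected problem. Section \ref{s4} computes the internal forces and the net force. The theorems are proved in Section \ref{s5}.

\medskip
\noindent\textbf{Notations.}\\
1. $g(z)=|z|^{p-1}z$, $g'(z)$ is its real differential, and $\beta=\min\{p-1,1\}$.\\
2. $\la f,h\ra=\operatorname{Re}\int f\bar h$, $H_0=-\Delta+1$ and $G_0=H_0^{-1}$ on $\R^N$.\\
3. $C,c,\eta$ are positive constants independent of $n$, and $o(1)$ refers to $n\to\infty$. We write $X=O^*(Y)$ if $|X|\le n^CY$.\\
4. In the plane, $\angle(x,x')\in(-\pi,\pi)$ is the oriented angle from $x$ to $x'$. It is used only when the segment $[x,x']$ avoids the origin.

\section{Ansatz}\label{s2}

Until Section \ref{s5} the assumptions of Theorem \ref{t2} are in force. We use the following standard facts; see \cite{Kw,CGNT}.
\begin{itemize}
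\item $w(x)=(c+o(1))|x|^{-\frac{N-1}2}\E^{-|x|}$ at infinity, $|\nabla^kw|\le C_kw$, and $w(x-\zeta)/w(\zeta)-\E^{x\cdot\zeta/|\zeta|}\to0$ in $C^\infty_{\rm loc}$ as $|\zeta|\to\infty$.
\item The bounded solutions of $H_0\phi=g'(w)\phi$ are the real linear combinations of $\I w,\partial_1w,\dots,\partial_Nw$.
\item $G_0(\E^{-s|x|})\le C_s\E^{-s|x|}$ for $0\le s<1$, and $G_0(\E^{-s|x|})\le C_sw$ for $s>1$.
\end{itemize}

\subsection{The operator}
On $\R^N\setminus\{0\}$ the potential with components $-\int_1^\infty t\sum_jx_jB_{jk}(tx)\,dt$ has field $\bm B$, so it differs from $\bm A$ by a closed form. After a change of gauge, and after decreasing $\mu>2$ slightly, we therefore have
\[
\bm A=\bm A^\flat+\bm A',\qquad |\bm A'|+|\nabla \bm A'|\le C\E^{-\mu|x|}.
\]
If $N=2$, then $\bm A^\flat$ is smooth and equals $\alpha|x|^{-2}(-x_2,x_1)$ for $|x|\ge1$, where $2\pi\alpha$ is the total flux. If $N\ge3$, then $\bm A^\flat=0$; in this case we set $\alpha=0$ and omit all terms $\alpha\angle(\cdot,\cdot)$. Put $D=\nabla-\I\bm A^\flat$ and
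\[
H=(\I\nabla+\bm A)^2+V=-D^2+1+\mathcal V,\qquad \mathcal V=2\I\bm A'\cdot D+\I\operatorname{div}\bm A'+|\bm A'|^2+V-1 .
\]
The coefficients of $\mathcal V$ are $O(\E^{-\mu|x|})$, and the components of $D$ commute for $|x|>1$. Fix $\rho>1$ with $K\subset B_\rho$.

Let $G$ be the inverse of $H$ with form domain $H^1_0(\Omega,\mathbb C)$. Functions on $\Omega$ are extended by zero. The diamagnetic inequality (see \cite{Si,HS}) and $V\ge1$ give
\begin{equation}\label{dia}
|(H+s)^{-1}f|\le(H_0+s)^{-1}|f|\qquad(s\ge0).
\end{equation}
In particular $|Gf|\le G_0|f|$, and $G$ also acts on $L^\infty$.

\subsection{The network}
The function $w^p*w=G_0(w^p*w^p)$ is radial, and $w^p*w^p$ decays at an exponential rate larger than $1$. Hence, up to $O(\E^{-(1+\eta)|x|})$ in $C^1$, it equals a positive multiple $J(|x|)$ of the Bessel kernel of $G_0$. We have
\[
J''+\frac{N-1}sJ'=J,\qquad \frac{J'(s)}{J(s)}=-1-\frac{N-1}{2s}+O(s^{-2}),
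\]
and so
\begin{equation}\label{kappa}
\kappa(s):=-\frac{sJ''(s)}{J'(s)}=s+\frac{N-1}2+O(s^{-1}),\qquad -\frac{sJ(s)}{J'(s)}=\kappa(s)-N+1 .
\end{equation}

Let $\gamma=\pi/8$ and $\sigma=2\sin\gamma<1$. For $n$ large and $\ell\in[(\log n)^2,2(\log n)^2]$, define $\ell_o$ and $\ell_s$ by
\begin{equation}\label{bal}
T:=|J'(\ell)|\cos\frac{\pi\alpha}{4n}=|J'(\ell_o)|\cos\frac{\pi\alpha}{8n}=\frac{|J'(\ell_s)|}\sigma .
\end{equation}
Then $\ell_o=\ell+O(n^{-2})$ and $\ell_s=\ell+\log(1/\sigma)+o(1)$. The quantity
\[
n_s:=\frac{n(2\ell_o-\ell)}{\sigma\ell_s}=\frac n\sigma\Big(1-\frac{\log(1/\sigma)+o(1)}\ell\Big)
\]
is continuous in $\ell$ and varies by more than $1$ over the interval. We fix $\ell$ so that $n_s$ is an integer. Note that every power of $\ell$ is $o(n)$, while $n^C\E^{-\eta\ell}\to0$ for all $C,\eta>0$.

In the plane $\R^2\times\{0\}\subset\R^N$ take two parallel regular octagons centred at $0$, with circumradii $r=n\ell/\sigma$ and $2n\ell_o/\sigma$. Join corresponding vertices by radial spokes, whose length is $n_s\ell_s$. This graph has $16$ vertices and $24$ edges. Divide each edge $\Gamma$ into $n_\Gamma$ equal \emph{bonds} of length $\ell_\Gamma$, as follows:
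\[
\begin{array}{l|ccc}
&\text{inner edge}&\text{outer edge}&\text{spoke}\\ \hline
n_\Gamma& n&2n&n_s\\
\ell_\Gamma&\ell&\ell_o&\ell_s\\
\varphi_\Gamma&-\pi\alpha/(4n)&\pi-\pi\alpha/(8n)&0
\end{array}
\]
The numbers $\varphi_\Gamma$ will be the phase jumps across the bonds. The octagons are oriented counterclockwise and the spokes outwards. Let $\xi_1,\dots,\xi_m$ be the endpoints of the bonds, and write $k\to j$ for a bond from $\xi_k$ to $\xi_j$. Edges meet at angles of at least $67.5^\circ$, and $2\sin(33.75^\circ)>1.11$. So two points that are not bonded are at distance more than $1.11\ell$.

We now choose reference phases. Set $\theta^0_j=0$ on the spokes. If $\xi_j$ is the $i$-th point after the initial vertex $\xi$ of an octagon edge $\Gamma$, set
\[
\theta^0_j=\alpha\angle(\xi,\xi_j)+i\varphi_\Gamma .
\]
This vanishes modulo $2\pi$ at both ends of $\Gamma$. Moreover, for every bond $k\to j$ of every edge $\Gamma$,
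\begin{equation}\label{phase}
\theta_j^0-\theta_k^0-\alpha\angle(\xi_k,\xi_j)=\varphi_\Gamma\pmod{2\pi}.
\end{equation}

For displacements $\by=(y_j,t_j)_{j}\in(\R^N\times\R)^m$ of positions and phases, the model energy is
\[
F_0(\by)=-\sum_\Gamma\ \sum_{k\to j\text{ in }\Gamma}J(|\xi_j-\xi_k+y_j-y_k|)\cos(\varphi_\Gamma+t_j-t_k).
\]
It is invariant under rigid motions of the points $\xi_j+y_j$ and under a common shift of the $t_j$. Let $\mathcal T$ be the tangent space at $\by=0$ to the orbit of these symmetries. Since the network is planar, $\dim\mathcal T=N+(2N-3)+1=3N-2$.

\begin{proposition}\label{rigid}
For large $n$ we have $\nabla F_0(0)=0$. The kernel of $\nabla^2F_0(0)$ is $\mathcal T$, and its other eigenvalues have modulus at least $n^{-C}\E^{-\ell}$.
\end{proposition}

\begin{proof}
By \eqref{bal}, the tension $T_\Gamma=|J'(\ell_\Gamma)|\cos\varphi_\Gamma$ equals $T$ on inner edges, $-T$ on outer edges and $\sigma T$ on spokes. At a point interior to an edge, the contributions of the two bonds to $\nabla F_0(0)$ cancel. At a vertex, the two octagon bonds exert a radial force of size $\sigma T$, which is opposite to that of the spoke. Their phase derivatives cancel each other, and the spoke has $\sin\varphi_\Gamma=0$. Thus $\nabla F_0(0)=0$, and $\mathcal T$ lies in the kernel of the Hessian.

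Let $(X,t)$ be the increment of $\by$ across a bond, and split $X$ into components along and across the bond. By \eqref{kappa}, the Hessian of the bond energy is
\[
\mathsf h_\Gamma(X,t)=\frac{T_\Gamma}{\ell_\Gamma}\Big[-\kappa(\ell_\Gamma)X_\parallel^2+|X_\perp|^2+(\kappa(\ell_\Gamma)-N+1)t^2+O\Big(\frac\ell n\Big)X_\parallel t\Big].
\]
Its eigenvalues have modulus at least $cT/\ell$. Write the increments along $\Gamma$ as $\Delta_\Gamma/n_\Gamma+\delta_i$, with $\sum_i\delta_i=0$. Then
\begin{equation}\label{split}
\nabla^2F_0(0)[\by,\by]=\sum_\Gamma\frac{\mathsf h_\Gamma(\Delta_\Gamma)}{n_\Gamma}+\sum_\Gamma\sum_i\mathsf h_\Gamma(\delta_i).
\end{equation}
The values of $\by$ at the vertices and the $\delta_i$ are linear coordinates. The change of coordinates and its inverse have norm $O^*(1)$. The second sum in \eqref{split} is nondegenerate in the $\delta_i$, with the required bound. So it suffices to study the first sum.

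Let $\mathbf x,\mathbf x'\in(\R^{N+1})^8$ be the values of $\by$ at the inner and outer vertices. Put $\kappa=\kappa(\ell)$ and $\kappa_s=\kappa(\ell_s)$, so that $\kappa_s-\kappa\to\log(1/\sigma)>0$. Up to the factor $\sigma T/r$ and a form with coefficients $O(\ell/n)$, the first sum is
\[
\mathcal P(\mathbf x)-\tfrac12\mathcal P(\mathbf x')+\mathcal S(\mathbf x'-\mathbf x).
\]
Here $\mathcal P$ is $\sigma^{-2}$ times the sum of $-\kappa X_\parallel^2+|X_\perp|^2+(\kappa-N+1)t^2$ over the increments along the eight sides. The form $\mathcal S$ is the sum over the eight spokes of the same expression with $\kappa_s$ in place of $\kappa$. The substitution $\mathbf x=\mathbf v+\mathbf z$, $\mathbf x'=2\mathbf v+\mathbf z$ gives
\[
\tfrac12\mathcal P(\mathbf z)+(\mathcal S-\mathcal P)(\mathbf v).
\]
We diagonalize both forms in the Fourier modes $\E^{2\I kl\gamma}$, $-3\le k\le4$, where $l$ numbers the vertices. Let $\lambda_k=\sin^2(k\gamma)/\sin^2\gamma$.

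\emph{Directions normal to the plane.} The eigenvalues of $\mathcal P$ and $\mathcal S-\mathcal P$ are $\lambda_k$ and $1-\lambda_k$. Each of the $N-2$ directions gives three zeros.

\emph{Phases.} The eigenvalues are $(\kappa-N+1)\lambda_k$ and $(\kappa_s-N+1)-(\kappa-N+1)\lambda_k$. The first vanishes only for $k=0$. The second equals $\kappa_s-\kappa$ for $k=\pm1$ and is large otherwise. This gives one zero.

\emph{Directions in the plane.} Let the radial and tangential displacements of the $l$-th vertex be $(x_1,-\I x_2)\E^{2\I kl\gamma}$. Up to factors of modulus one, the increments along and across a side are
\[
\sigma(a_kx_1+b_kx_2)\quad\text{and}\quad\sigma(b_kx_1+a_kx_2),\qquad a_k=\cos k\gamma,\quad b_k=\sin k\gamma\,\cot\gamma .
\]
So the matrices of $\mathcal P$ and $\mathcal S$ are
\[
\mathcal P_k=\begin{pmatrix}a_k&b_k\\b_k&a_k\end{pmatrix}\begin{pmatrix}-\kappa&0\\0&1\end{pmatrix}\begin{pmatrix}a_k&b_k\\b_k&a_k\end{pmatrix},\qquad \mathcal S_k=\begin{pmatrix}-\kappa_s&0\\0&1\end{pmatrix},
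\]
with entries $O(\ell)$. We have $\det\mathcal P_k=-\kappa(1-\lambda_k)^2$. For $k=\pm1$ the eigenvalues of $\mathcal P_k$ are $0$ and $2(1-\kappa)\cos^2\gamma$. Next, $\det(\mathcal S_k-\mathcal P_k)=-\kappa\kappa_sb_k^2+O(\ell)$, where $b_k\neq0$ for $k\ne0$. Finally $\mathcal S_0-\mathcal P_0=\operatorname{diag}(\kappa-\kappa_s,0)$. This gives three zeros.

Altogether there are $3N-2$ zeros, and all other eigenvalues have modulus at least $c$. After a perturbation of size $O(\ell/n)$, at most $3N-2$ eigenvalues have modulus below $c/2$. Since $\dim\mathcal T=3N-2$, the proposition follows.
\end{proof}

\subsection{The approximate solution}
We call $\bp=(\zeta_j,\theta_j)_j\in(\R^N\times\R)^m$ \emph{admissible} if $|\zeta_j|>\sqrt n$ for all $j$, $\big||\zeta_j-\zeta_k|-\ell\big|<1$ for bonded pairs, and $|\zeta_j-\zeta_k|>1.1\ell$ for all other pairs. The estimates below are uniform over admissible $\bp$.

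Let $\hat w$ be $w$ multiplied by a standard radial cut-off that equals $1$ on $B_{3\ell}$ and is supported in $B_{4\ell}$. Choose $z_0,\dots,z_N\in C_c^\infty(B_1)$ dual to $\I w,-\partial_1w,\dots,-\partial_Nw$, with $z_0$ imaginary and the others real. Put $w_j=w(\cdot-\zeta_j)$ and
\[
U_j=\E^{\I\theta_j+\I\alpha\angle(\zeta_j,x)}\hat w(x-\zeta_j),\qquad Z_{j,b}=\E^{\I\theta_j+\I\alpha\angle(\zeta_j,x)}z_b(x-\zeta_j),\qquad U=\sum_jU_j .
\]
We differentiate in the parameters covariantly:
\[
\partial_{j,0}=\frac{\partial}{\partial\theta_j},\qquad \partial_{j,b}=\frac\partial{\partial\zeta_{j,b}}+A^\flat_b(\zeta_j)\frac\partial{\partial\theta_j}\quad(1\le b\le N).
\]
Then $Y_{j,b}:=\partial_{j,b}U_j$ equals $\I U_j$ for $b=0$ and $-D_bU_j$ for $b\ge1$. On $B_{4\ell}(\zeta_j)$ the phase factor removes $\bm A^\flat$, and the coefficients of $\mathcal V$ are $O(\E^{-\sqrt n})$. Hence
\begin{equation}\label{local}
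HU_j=g(U_j)+O(\E^{-3\ell}),\qquad HY_{j,b}=g'(U_j)Y_{j,b}+O(\E^{-3\ell}),
\end{equation}
with errors supported in $B_{4\ell}(\zeta_j)$. Also $\la Z_{k,b'},Y_{j,b}\ra=\delta_{jk}\delta_{bb'}+O(\E^{-\ell})$.

\begin{proposition}\label{err}
$\|HU-g(U)\|_\infty+\|g(U)-\sum_jg(U_j)\|_\infty=O^*(\E^{-(1+\beta)\ell/2})$.
\end{proposition}

\begin{proof}
The balls $\mathcal B_j=B_{(\ell-1)/2}(\zeta_j)$ are disjoint. In $\mathcal B_j$, with $s=|x-\zeta_j|$, we have $|U_j|\le C\E^{-s}$ and $\sum_{k\ne j}|U_k|=O^*(\E^{s-\ell})$. So there
\[
g(U)-\sum_kg(U_k)=O^*(\E^{-\beta s}\E^{s-\ell})=O^*(\E^{-(1+\beta)\ell/2}).
\]
Outside these balls every term is $O^*(\E^{-p\ell/2})$. Now use \eqref{local}.
\end{proof}

\section{The linear problem and the nonlinear problem}\label{s3}

We write $\mathbf c\cdot Z=\sum_{j,b}c_{j,b}Z_{j,b}$ for real numbers $c_{j,b}$, and $|\mathbf c|=\max|c_{j,b}|$.

\begin{proposition}\label{lin}
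For large $n$ and every $h\in L^\infty$, the problem
\begin{equation}\label{linp}
\phi=G\big(g'(U)\phi+h+\mathbf c\cdot Z\big),\qquad \la Z_{j,b},\phi\ra=0\quad\text{for all }j,b,
\end{equation}
has a unique solution $(\phi,\mathbf c)$ with $\phi\in L^\infty$. It satisfies $\|\phi\|_\infty+|\mathbf c|\le C\|h\|_\infty$.
\end{proposition}

\begin{proof}
Test the equation with $Y_{j,b}$. By \eqref{local}, and since $\int|g'(U)-g'(U_j)||Y_{j,b}|=o(1)$, we get
\[
|\mathbf c|\le C\|h\|_\infty+o(1)\|\phi\|_\infty .
\]
Suppose that $\|\phi\|_\infty=1$ and $\|h\|_\infty\to0$ along a sequence $n\to\infty$. Then $|\phi|\le CG_0(|U|^{p-1})+o(1)$ by \eqref{dia}. So $|\phi|\ge\frac12$ at some point within bounded distance of some $\zeta_j$. Translate by $\zeta_j$ and remove the phase factor of $U_j$. By elliptic estimates, a subsequence converges locally uniformly to a nonzero bounded solution of $H_0\phi=g'(w)\phi$ that is orthogonal to $z_0,\dots,z_N$. This is impossible, so the a priori estimate holds.

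Since $U$ has compact support in $\Omega$, interior estimates show that $(Gg'(U))^2$ is compact on $L^\infty$. Thus \eqref{linp} is a Fredholm problem of index zero, and existence follows from uniqueness.
\end{proof}

\begin{proposition}\label{nonlin}
For large $n$ and admissible $\bp$ there is a unique pair $(\phi,\mathbf c)$ with $\|\phi\|_\infty\le\E^{-\ell/2}$ such that $u=U+\phi$ satisfies
\begin{equation}\label{proj}
u=Gv,\qquad v:=g(u)+\mathbf c\cdot Z,\qquad \la Z_{j,b},\phi\ra=0\quad\text{for all }j,b .
\end{equation}
The map $\bp\mapsto u\in H^1_0(\Omega,\mathbb C)$ is $C^1$. There are $p_1\in(1,p)$ and $\eta>0$ such that
\begin{gather}
\|\phi\|_\infty+|\mathbf c|=O^*(\E^{-(1+\beta)\ell/2}),\label{size}\\
\Big|v-\sum_jg(U_j)\Big|\le\E^{-\eta\ell}\sum_j\E^{-p_1|x-\zeta_j|}.\label{tail}
\end{gather}
\end{proposition}

\begin{proof}
Problem \eqref{proj} is \eqref{linp} with
\[
h=g(U)-HU+\big[g(U+\phi)-g(U)-g'(U)\phi\big].
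\]
The bracket is $O(|\phi|^{1+\beta})$, and its Lipschitz constant on the ball $\|\phi\|_\infty\le \E^{-\ell/2}$ is $o(1)$. Propositions \ref{err} and \ref{lin} and the contraction principle give existence, uniqueness and \eqref{size}. The implicit function theorem shows that $\bp\mapsto(u,\mathbf c)$ is $C^1$, with $u$ taken in $L^\infty$.

Fix $s\in(1/p,1)$ and put $W=\sum_j\E^{-s|x-\zeta_j|}$. Both $u$ and $\mathbf c$ are bounded, and $|u|$ is small far from the points $\zeta_j$. So for each $\delta>0$ and large $n$ we have $|v|\le\delta|u|+C_\delta W$, and hence
\[
|u|\le\delta G_0|u|+C_\delta G_0W .
\]
For small $\delta$, iteration gives $|u|\le CW$. In particular $g'(u)$ decays exponentially. Therefore $\bp\mapsto v$ is $C^1$ into $L^2$, and $u=Gv$ is $C^1$ into $H^1_0$.

The left side of \eqref{tail} is at most $CW^p=O^*(\sum_j\E^{-sp|x-\zeta_j|})$. It is also $O^*(\E^{-\ell/2})$, by \eqref{size} and Proposition \ref{err}. Since $sp>1$, a weighted geometric mean of the two bounds gives \eqref{tail}.
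\end{proof}

\section{Variational reduction}\label{s4}

With $u=u(\bp)$ from Proposition \ref{nonlin}, set
\[
F(\bp)=\frac12\int|(\I\nabla+\bm A)u|^2+\frac12\int V|u|^2-\frac1{p+1}\int|u|^{p+1}.
\]
This function is $C^1$, and it is unchanged by a common shift of the phases. For any derivative $\partial$ in $\bp$,
\begin{equation}\label{dF}
\partial F=\la\mathbf c\cdot Z,\partial u\ra .
\end{equation}

\subsection{The internal forces}

\begin{proposition}\label{int}
For large $n$, if $\bp$ is a critical point of $F$, then $u(\bp)$ solves \eqref{gen}. Moreover, for some $\eta_0>0$,
\begin{equation}\label{grad}
\partial_{j,b}F=\partial_{j,b}\Big[-\sum_{k\to i}J(|\zeta_i-\zeta_k|)\cos\big(\theta_i-\theta_k-\alpha\angle(\zeta_k,\zeta_i)\big)\Big]+O(\E^{-(1+\eta_0)\ell}).
\end{equation}
\end{proposition}

\begin{proof}
Write $Y=Y_{j,b}$. Differentiating the orthogonality conditions and using \eqref{dF}, we find
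\[
\partial_{j,b}F=\la\mathbf c\cdot Z,Y\ra+O^*(|\mathbf c|\,\|\phi\|_\infty)=c_{j,b}+o(|\mathbf c|).
\]
So $\mathbf c=0$ at a critical point, which is the first claim.

For the second, let $R=g(u)-g(U_j)-g'(U_j)(u-U_j)$. The function $g'(U_j)U_j-g(U_j)=(p-1)g(U_j)$ is orthogonal to $Y$. Thus \eqref{local} gives
\[
\la\mathbf c\cdot Z,Y\ra=\la u,HY\ra-\la g(u),Y\ra=-\la R,Y\ra+O(\E^{-2\ell}).
\]
We estimate $R$ in three regions, using \eqref{size}.

In $\mathcal B_j$ we use the inequality $|g(z+h)-g(z)-g'(z)h|\le C|z|^{\beta-1}|h|^2$, valid for bounded $z,h$. With $s=|x-\zeta_j|$ and $|Y|\le C|U_j|$, it gives
\[
|R||Y|=O^*\big(\E^{-\beta s}\E^{2s-2\ell}+\|\phi\|_\infty^2\big)=O^*(\E^{-(1+\beta/2)\ell}).
\]
In $\mathcal B_k$ with $k\ne j$, put $s=|x-\zeta_k|$. There $u=O^*(\E^{-s})$ and $|U_j|+|Y|=O^*(\E^{s-\ell})$. As in Proposition \ref{err}, $g(u)-g(U_k)=O^*(\E^{-(1+\beta)\ell/2})$. Hence
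\[
|R-g(U_k)||Y|\le|g(u)-g(U_k)||Y|+C|U_j|^\beta(|u|+|U_j|)|Y|=O^*(\E^{-(1+\beta/2)\ell}).
\]
Outside all the balls, $u$, $U_j$ and $Y$ are $O^*(\E^{-\ell/2})$, and $|R||Y|$ obeys the same bound. So does $|g(U_k)||Y|$ outside $\mathcal B_k$. Since $Y$ is supported in $B_{4\ell}(\zeta_j)$, we conclude that
\[
\partial_{j,b}F=-\sum_{k\ne j}\partial_{j,b}\la g(U_k),U_j\ra+O^*(\E^{-(1+\beta/2)\ell}).
\]
Finally,
\[
\la g(U_k),U_j\ra=\cos\big(\theta_j-\theta_k-\alpha\angle(\zeta_k,\zeta_j)\big)\,(\hat w^p*\hat w)(\zeta_j-\zeta_k).
\]
Pairs that are not bonded contribute $O^*(\E^{-1.1\ell})$. For bonded pairs the convolution equals $J$ up to $O(\E^{-(1+\eta)\ell})$ in $C^1$. This proves \eqref{grad}.
\end{proof}

\subsection{The net force}
Let $\Pi\subset\R^2$ be the filled inner octagon. Denote its inradius by $r_0=r\cos\gamma$ and its outer unit normals by $\nu_1,\dots,\nu_8$. Put
\[
\tau=n^{-1/2}\quad\text{if }N=2,\qquad \tau=\tfrac12\quad\text{if }N\ge3 .
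\]
For $a=(a',a'')\in\R^2\times\R^{N-2}$ with $a'\in(1-\tau)\Pi$ and $|a''|\le r$, for $\mathcal R\in SO(N)$, and for $|\by|\le1/n$, define
\begin{equation}\label{coord}
\zeta_j=\mathcal R(\xi_j+y_j-a),\qquad \theta_j=\theta_j^0+t_j+\alpha\angle(\xi_j,\xi_j+y_j-a).
\end{equation}
Thus $a$ is the position of the origin as seen from the network. These configurations are admissible, and we write $F=F(a,\mathcal R,\by)$. By \eqref{phase}, the bracket in \eqref{grad} is exactly $F_0(\by)$. Therefore
\begin{equation}\label{grady}
\nabla_\by F=\nabla F_0(\by)+O^*(\E^{-(1+\eta_0)\ell}).
\end{equation}
The derivative in $a$ is much smaller than this error. Nevertheless its sign can be determined.

\begin{proposition}\label{force}
For large $n$, and for all $(a,\mathcal R,\by)$ as above:
\begin{itemize}
\item[(i)] if $a'\cdot\nu_l=(1-\tau)r_0$, then $\nu_l\cdot\nabla_{a'}F>0$;
\item[(ii)] if $N\ge3$ and $|a''|=r$, then $a''\cdot\nabla_{a''}F<0$.
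\end{itemize}
\end{proposition}

\begin{proof}
Let $\be'=(\nu_l,0)$ in case (i) and $\be'=(0,-a''/r)$ in case (ii). Put $\be=\mathcal R\be'$ and $F'=\be'\cdot\nabla_aF$. We must show that $F'>0$. It suffices to prove this along a subsequence of any sequence of such parameters with $n\to\infty$. So we may assume that $\be\to\be_*$. We suppress the index $n$.

\medskip\noindent\emph{Step 1. An exact formula.}
When $a$ moves in the direction $\be'$, the derivatives of $U_j$ and $Z_{j,b}$ are $D_\be U_j$ and $D_\be Z_{j,b}$. Hence $\la Z_{j,b},u\ra=\la Z_{j,b},U\ra$ stays constant. Let $\chi$ be a fixed smooth function equal to $0$ on $B_{2\rho}$ and to $1$ outside $B_{3\rho}$. By \eqref{dF},
\[
F'=-\la \mathbf c\cdot D_\be Z,u\ra=\la\mathbf c\cdot Z,D_\be u\ra=\la v-g(u),\chi D_\be u\ra .
\]
For $\Psi=Gf$ with $f\in L^2$, set $\mathfrak F(\Psi)=\la f,\chi D_\be\Psi\ra$. Then
\begin{equation}\label{exact}
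F'=\mathfrak F(u)+\frac1{p+1}\int\partial_\be\chi\,|u|^{p+1}.
\end{equation}
The components of $D$ commute on the support of $\chi$, so integration by parts gives
\[
\mathfrak F(\Psi)=\int\Big[\operatorname{Re}\big((\nabla\chi\cdot D\Psi)\overline{D_\be\Psi}\big)-\tfrac12\partial_\be\chi\,(|D\Psi|^2+|\Psi|^2)\Big]+\la\mathcal V\Psi,\chi D_\be\Psi\ra .
\]
Thus $\mathfrak F$ is a gauge invariant quadratic form. It is bounded with respect to the norm
\[
\|\Psi\|_\mu^2=\int\E^{-\mu|x|}(|\Psi|^2+|\nabla\Psi|^2).
\]
Testing $H\Psi=f$ with $\E^{-\mu\sqrt{1+|x|^2}}\Psi$ and using \eqref{dia}, we also get
\begin{equation}\label{cacc}
\|Gf\|_\mu^2\le C\int\E^{-\mu|x|}\big(|f|^2+(G_0|f|)^2\big).
\end{equation}

\medskip\noindent\emph{Step 2. The nearest peaks.}
Let $d=\operatorname{dist}(a',\partial\Pi)$, so that $\tau r_0\le d\le r_0$ and $|a''|\le Cd$. Put
\[
\mathcal N=\{j:|\xi_j-a'|\le1.01\,d\},\qquad M=\sum_{j\in\mathcal N}w(\zeta_j).
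\]
Some $j$ satisfies $|\xi_j-a'|\le d+\ell$. Hence $|\zeta_k|\ge\min_j|\zeta_j|+cd$ for $k\notin\mathcal N$. Since $d\ge\sqrt n$,
\begin{equation}\label{far}
M\to0,\qquad \sum_{k\notin\mathcal N}w(\zeta_k)=o(M).
\end{equation}
The points $\xi_j$ with $j\in\mathcal N$ lie on the inner octagon or on the spokes. We claim that
\begin{equation}\label{cone}
\omega_j\cdot\be\ge c\quad\text{for }j\in\mathcal N,\qquad \omega_j:=\zeta_j/|\zeta_j| .
\end{equation}
In case (ii), $\zeta_j\cdot\be=r+o(1)$ and $|\zeta_j|\le Cr$, so the claim is clear. Consider case (i). Since $\xi_j$ is not in the interior of $\Pi$, there is $k$ with
\[
(\xi_j-a')\cdot\nu_k\ge r_0-a'\cdot\nu_k\ge d .
\]
For $j\in\mathcal N$, the angle between $\xi_j-a'$ and $\nu_k$ is then less than $9^\circ$, and $r_0-a'\cdot\nu_k\le1.01d$. As $a'$ lies on the $l$-th side of $(1-\tau)\Pi$ and $\tau\le\frac12$, the $k$-th side is the $l$-th one or a neighbour of it. Thus $(\xi_j-a')\cdot\nu_l\ge d/2$. Since $|\zeta_j|\le Cd$, \eqref{cone} follows.

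Let $\Sigma_s$ be the open $s$-neighbourhood of the ray $\{-t\be_*:t\ge0\}$, and let $\Sigma=\Sigma_{4\rho}$. We change gauge so that $\bm A^\flat=0$ outside $\Sigma_{2\rho}$. If $N\ge3$ there is nothing to do. If $N=2$ we use the gauge function $\alpha\angle(\be_*,x)$, cut off inside $\Sigma_{2\rho}$; the new $\bm A^\flat$ is still bounded. For $j\in\mathcal N$ the function $U_j$ now has a constant phase, and
\begin{equation}\label{align}
\text{these phases all equal $\vartheta+o(1)$, with $\vartheta$ independent of $j\in\mathcal N$.}
\end{equation}
Indeed, for $N\ge3$ the phase is $t_j=o(1)$. For $N=2$ it is, by \eqref{coord},
\[
\theta_j-\alpha\angle(\be_*,\zeta_j)=\theta_j^0-\alpha\angle(\nu_l,\xi_j)+o(1).
\]
The right side is a Lipschitz function of $\xi_j/r$, up to the $o(1)$ term, and these points lie within $3\tau=o(1)$ of each other.

Fix $\lambda\in(1,\mu/2)$. The asymptotics of $w$ and \eqref{cone} give
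\begin{equation}\label{dom}
w_j(x)\le Cw(\zeta_j)\E^{\lambda|x|}\ \ \text{for all }j\text{ and }x,\qquad w_j(x)\le Cw(\zeta_j)\E^{-c|x|}\ \ \text{for }j\in\mathcal N,\ x\in\Sigma .
\end{equation}

\medskip\noindent\emph{Step 3. Reduction to a linear wave.}
Set
\[
f=\frac1M\sum_{j\in\mathcal N}w_j^p,\qquad h=G_0f=\frac1M\sum_{j\in\mathcal N}w_j,\qquad \Psi=Gf .
\]
By \eqref{tail} and \eqref{align}, the function $\tilde v=v-\E^{\I\vartheta}Mf$ satisfies
\[
|\tilde v|\le o(1)\sum_{j\in\mathcal N}\E^{-p_1|x-\zeta_j|}+C\sum_{j\notin\mathcal N}\E^{-p_1|x-\zeta_j|}.
\]
Since $p_1>1$, \eqref{far} and \eqref{dom} give $|\tilde v|+G_0|\tilde v|\le o(M)\E^{\lambda|x|}$. Also $f+h\le C\E^{\lambda|x|}$. By \eqref{cacc},
\[
\|\Psi\|_\mu\le C,\qquad \|u-\E^{\I\vartheta}M\Psi\|_\mu=o(M),
\]
and $|u|\le CM$ on $B_{3\rho}$. So \eqref{exact} becomes
\begin{equation}\label{red}
F'=M^2\big(\mathfrak F(\Psi)+o(1)\big).
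\end{equation}

Outside $\Sigma$ we have $\chi D_\be=\partial_\be$. In $\Sigma$ we have $f\le CM^{p-1}\E^{-c|x|}$ and $|\Psi|\le h\le C$. Therefore $\mathfrak F(\Psi)=\la f,\partial_\be\Psi\ra+o(1)$. Since $\la\partial_\be f,G_0f\ra=0$, this reads
\begin{equation}\label{scat}
\mathfrak F(\Psi)=\la\partial_\be f,(G_0-G)f\ra+o(1).
\end{equation}

\medskip\noindent\emph{Step 4. Replacing $\partial_\be f$ by a positive function.}
Let $\varpi=1_\Sigma+\E^{-\mu|x|}$ and $[k]^2=\int\varpi\,(|k|^2+|\nabla k|^2+|\nabla^2k|^2)$. We claim that
\begin{equation}\label{bil}
|\la f_1,(G_0-G)f_2\ra|\le C\,[G_0f_1]\,[G_0f_2]\qquad(f_1,f_2\in L^2).
\end{equation}
To see this, let $h_i=G_0f_i$. Let $\psi$ be smooth with bounded derivatives, equal to $1$ on $\Sigma_{3\rho}$ and supported in $\Sigma$. Then
\[
Gf_i=(1-\psi)h_i+Gk_i,\qquad k_i=H_0(\psi h_i)-\mathcal V((1-\psi)h_i),
\]
and $|k_i|\le C\varpi\,(|h_i|+|\nabla h_i|+|\nabla^2h_i|)$. Since $G$ is symmetric,
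\[
\la f_1,(G_0-G)f_2\ra=\la H_0h_1,\psi h_2\ra-\la(1-\psi)h_1,k_2\ra-\la Gk_1,k_2\ra .
\]
Each term is bounded by $C[h_1][h_2]$, which proves \eqref{bil}.

Now put $f_+=M^{-1}\sum_{j\in\mathcal N}(\omega_j\cdot\be)\,w_j^p$, which is positive by \eqref{cone}. We have
\[
G_0(\partial_\be f-f_+)=\frac1M\sum_{j\in\mathcal N}\big(\partial_\be w_j-(\omega_j\cdot\be)w_j\big).
\]
This tends to $0$ in $C^2_{\rm loc}$, by the asymptotics of $w$. By \eqref{dom} and dominated convergence it tends to $0$ in the norm $[\,\cdot\,]$, and $[h]\le C$. So \eqref{scat} and \eqref{bil} give
\begin{equation}\label{pos}
\mathfrak F(\Psi)=\int f_+\,(h-\operatorname{Re}\Psi)+o(1)\ \ge\ \int f_+\,q+o(1),\qquad q:=h-|\Psi| .
\end{equation}

\medskip\noindent\emph{Step 5. Strict diamagnetism.}
By \eqref{dia}, $q\ge0$. For $s>0$ we have $\Psi=(H+s)^{-1}(f+s\Psi)$ and $h=(H_0+s)^{-1}(f+sh)$. So \eqref{dia} also gives
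\begin{equation}\label{super}
q\ge s(H_0+s)^{-1}q .
\end{equation}
Letting $s\to\infty$ shows that $H_0q\ge0$ in $\R^N$.

Along a subsequence, $h\to h_*$ locally uniformly, and $\Psi\to\Psi_*$ weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. Here $H_0h_*=0$ and $h_*(0)=1$, so $h_*>0$. Moreover $H\Psi_*=0$ in $\Omega$, and $\Psi_*=0$ a.e.\ on $K$.

Suppose that $|\Psi_*|\equiv h_*$. Then $K$ has empty interior, so $K=\emptyset$. Hence $\Psi_*$ is $C^1$, and $\Psi_*=h_*\E^{\I S}$ with $S$ real. The real part of $\E^{-\I S}H\Psi_*=0$ is
\[
\big(|\nabla S-\bm A|^2+V-1\big)h_*=0 .
\]
Thus $\bm B\equiv0$ and $V=1$ a.e., which is the excluded case.

It follows that $\int_{B_L}q\ge c$ for some fixed $L$. By \eqref{super} with $s=1$, we have $q\ge c$ on $B_2$. Comparison with the Bessel kernel outside $B_1$ then gives $q\ge cw$ in $\R^N$. Consequently, by \eqref{cone},
\[
\int f_+q\ \ge\ \frac cM\sum_{j\in\mathcal N}(w^p*w)(\zeta_j)\ \ge\ \frac cM\sum_{j\in\mathcal N}w(\zeta_j)=c .
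\]
With \eqref{red} and \eqref{pos}, this gives $F'\ge cM^2>0$.
\end{proof}

\section{Proof of the main theorems}\label{s5}

\begin{proof}[Proof of Theorem \ref{t2}]
By Proposition \ref{rigid}, $\mathcal T^\perp$ is the sum of the positive and negative spectral subspaces of $\nabla^2F_0(0)$. For $\by\in\mathcal T^\perp$ write $\by=\by^++\by^-$ accordingly. Put $\delta_n=\E^{-\eta_0\ell/2}$ and
\[
\mathcal X=(1-\tau)\Pi\times\{|\by^+|\le\delta_n\}\times SO(N),\qquad \mathcal D=\{|a''|\le r\}\times\{|\by^-|\le\delta_n\}.
\]
We regard $F$ as a function on the compact set $\mathcal X\times\mathcal D$.

The third derivatives of $F_0$ are $O^*(\E^{-\ell})$. So if $|\by^\pm|=\delta_n$, Proposition \ref{rigid} and \eqref{grady} give
\[
\pm\,\by^\pm\cdot\nabla_\by F\ge\E^{-\ell}\big(n^{-C}\delta_n^2-n^C\delta_n^3-n^C\delta_n\E^{-\eta_0\ell}\big)>0 .
\]
Combine this with Proposition \ref{force}. The outer normal derivative of $F$ is positive on every face of $\partial\mathcal X\times\mathcal D$, and negative on every face of $\mathcal X\times\partial\mathcal D$.

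Suppose that $F$ has no critical point in $\mathcal X\times\mathcal D$. Take a smooth vector field uniformly close to $-\nabla F$. Then $F$ decreases at a uniform rate along its trajectories. The field points strictly inwards on the faces of the first kind and strictly outwards on those of the second kind. So every trajectory leaves $\mathcal X\times\mathcal D$ in finite time through $\mathcal X\times\partial\mathcal D$, and the exit point depends continuously on the initial point. Fix an interior point $x_0$ of $\mathcal X$. Map $z\in\mathcal D$ to the $\mathcal D$-component of the exit point of $(x_0,z)$. This is a retraction of the convex body $\mathcal D$ onto its boundary, contradicting Brouwer's theorem. Hence $F$ has a critical point $(a,\mathcal R,\by)$.

We check that it is critical with respect to all of $\bp$. With this $\mathcal R$ fixed, use the local coordinates
\[
\big(\mathcal R^{-1}\zeta_j,\ \theta_j-\alpha\angle(\xi_j,\mathcal R^{-1}\zeta_j)\big)_j .
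\]
In them, $dF$ vanishes on $\mathcal T^\perp$. It also vanishes on the space $\mathcal T_\by$ spanned by the common phase shift and the infinitesimal rigid motions of the points $\xi_j+y_j$. Each unit vector of $\mathcal T$ is generated by a phase shift and an infinitesimal rigid motion of size $O^*(1)$. It therefore lies within $O^*(|\by|)=o(1)$ of $\mathcal T_\by$. So $\mathcal T^\perp+\mathcal T_\by$ is the whole space, and $dF=0$.

By Proposition \ref{int}, $u_n=u(\bp)$ solves \eqref{gen}. Its form follows from \eqref{size} and the admissibility of $\bp$.

If $\bm A=0$, then $\alpha=0$ and $\theta^0_j\in\pi\mathbb Z$. We freeze all $t_j$ at $0$. Then $U$ is real. By uniqueness in Proposition \ref{nonlin}, $u$ is real and all $c_{j,0}$ vanish. The Hessian in Proposition \ref{rigid} does not couple positions with phases when $\alpha=0$. So the same argument applies to the position variables alone, and it gives a real solution.
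\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
The substitution $x=\e y$ turns \eqref{main} into \eqref{gen} with $K=\emptyset$, $V\equiv1$ and the field $\e\bm B(\e y)$. This field decays at the rate $\e\mu>2$. If $\bm B\not\equiv0$, Theorem \ref{t2} gives solutions with $\int|u_n|^{p+1}\,dy\ge cn$. If $\bm B\equiv0$, the equation is gauge equivalent to $-\Delta u+u=|u|^{p-1}u$, which has radial solutions of arbitrarily large energy \cite{BeL}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AMPW} W. Ao, M. Musso, F. Pacard, J. Wei, Solutions without any symmetry for semilinear elliptic problems, J. Funct. Anal. 270 (2016).
\bibitem{AMW} W. Ao, M. Musso, J. Wei, Nondegeneracy of nonradial sign-changing solutions to the nonlinear Schr\"odinger equation, Bull. Soc. Math. France 147 (2019).
\bibitem{AW} W. Ao, J. Wei, Infinitely many positive solutions for nonlinear equations with non-symmetric potentials, Calc. Var. PDE 51 (2014).
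\bibitem{AS} G. Arioli, A. Szulkin, A semilinear Schr\"odinger equation in the presence of a magnetic field, Arch. Ration. Mech. Anal. 170 (2003).
\bibitem{BLi} A. Bahri, Y. Y. Li, On a min-max procedure for the existence of a positive solution for certain scalar field equations in $\R^N$, Rev. Mat. Iberoamericana 6 (1990).
\bibitem{BL} A. Bahri, P.-L. Lions, On the existence of a positive solution of semilinear elliptic equations in unbounded domains, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 14 (1997).
\bibitem{BC} V. Benci, G. Cerami, Positive solutions of some nonlinear elliptic problems in exterior domains, Arch. Ration. Mech. Anal. 99 (1987).
\bibitem{BeL} H. Berestycki, P.-L. Lions, Nonlinear scalar field equations II, Arch. Ration. Mech. Anal. 82 (1983).
\bibitem{BNV} D. Bonheure, M. Nys, J. Van Schaftingen, Properties of groundstates of nonlinear Schr\"odinger equations under a weak constant magnetic field, arXiv:1607.00170.
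\bibitem{Ce} G. Cerami, Some nonlinear elliptic problems in unbounded domains, Milan J. Math. 74 (2006).
\bibitem{CC} G. Cerami, M. Clapp, Sign changing solutions of semilinear elliptic problems in exterior domains, Calc. Var. PDE 30 (2007).
\bibitem{CDS} G. Cerami, G. Devillanova, S. Solimini, Infinitely many bound states for some nonlinear scalar field equations, Calc. Var. PDE 23 (2005).
\bibitem{CPS} G. Cerami, D. Passaseo, S. Solimini, Infinitely many positive solutions to some scalar field equations with nonsymmetric coefficients, Comm. Pure Appl. Math. 66 (2013).
\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi, T.-P. Tsai, Spectra of linearized operators for NLS solitary waves, SIAM J. Math. Anal. 39 (2007).
\bibitem{CJT} S. Cingolani, L. Jeanjean, K. Tanaka, Multiple complex-valued solutions for nonlinear magnetic Schr\"odinger equations, arXiv:1604.06188.
\bibitem{CS} S. Cingolani, S. Secchi, Semiclassical limit for nonlinear Schr\"odinger equations with electromagnetic fields, J. Math. Anal. Appl. 275 (2002).
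\bibitem{CW} M. Clapp, T. Weth, Multiple solutions of nonlinear scalar field equations, Comm. Partial Differential Equations 29 (2004).
\bibitem{Co} C. Conley, Isolated Invariant Sets and the Morse Index, CBMS 38, Amer. Math. Soc., 1978.
\bibitem{DWY} M. del Pino, J. Wei, W. Yao, Intermediate reduction method and infinitely many positive solutions of nonlinear Schr\"odinger equations with non-symmetric potentials, Calc. Var. PDE 53 (2015).
\bibitem{DV} J. Di Cosmo, J. Van Schaftingen, Semiclassical stationary states for nonlinear Schr\"odinger equations under a strong external magnetic field, arXiv:1312.5467.
\bibitem{EL} M. J. Esteban, P.-L. Lions, Stationary solutions of nonlinear Schr\"odinger equations with an external magnetic field, in Partial Differential Equations and the Calculus of Variations I, Birkh\"auser, 1989.
\bibitem{FW} A. Floer, A. Weinstein, Nonspreading wave packets for the cubic Schr\"odinger equation with a bounded potential, J. Funct. Anal. 69 (1986).
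\bibitem{HS} D. Hundertmark, B. Simon, A diamagnetic inequality for semigroup differences, J. Reine Angew. Math. 571 (2004).
\bibitem{Kw} M. K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$, Arch. Ration. Mech. Anal. 105 (1989).
\bibitem{LPW} G. Li, S. Peng, C. Wang, Infinitely many solutions for nonlinear Schr\"odinger equations with electromagnetic fields, J. Differential Equations 251 (2011).
\bibitem{MP} R. Molle, D. Passaseo, Infinitely many positive solutions of nonlinear Schr\"odinger equations, Calc. Var. PDE 60 (2021).
\bibitem{MPW} M. Musso, F. Pacard, J. Wei, Finite-energy sign-changing solutions with dihedral symmetry for the stationary nonlinear Schr\"odinger equation, J. Eur. Math. Soc. 14 (2012).
\bibitem{PWY} S. Peng, C. Wang, S. Yan, Construction of solutions via local Pohozaev identities, J. Funct. Anal. 274 (2018).
\bibitem{Si} B. Simon, Kato's inequality and the comparison of semigroups, J. Funct. Anal. 32 (1979).
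\bibitem{WZ} L. Wang, C. Zhao, Concentrations for nonlinear Schr\"odinger equation with magnetic potential and constant electric potential, arXiv:2203.10464.
\bibitem{WY} J. Wei, S. Yan, Infinitely many positive solutions for the nonlinear Schr\"odinger equations in $\R^N$, Calc. Var. PDE 37 (2010).
\end{thebibliography}

\end{document}
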